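\documentclass[fleqn,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[margin=2.8cm]{geometry}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\e}{\varepsilon}
\newcommand{\A}{\mathcal A}
\newcommand{\C}{\mathcal C}
\newcommand{\he}{h_{\mathrm e}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\gr}{graph}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{definition}[thm]{Definition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\title{The quartic line energy of N\'eel walls in the concertina pattern}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the reduced micromagnetic energy of the concertina pattern in a thin ferromagnetic strip. Otto and Steiner found the order of magnitude of its minimum in large external fields, guided by a heuristic sharp-interface model in which a N\'eel wall costs the fourth power of its jump. We prove that this model is the $\Gamma$-limit, on the whole energy space and with no $BV$ or $L^\infty$ assumption. In particular it gives the exact prefactor of the minimal energy. Limit states can have infinite entropy production, so kinetic methods do not apply. We use instead a Lagrangian representation by an ordered family of curves, whose bending is paid for by the stray field.
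\end{abstract}

\section{Introduction}

\subsection{Model}

When the field applied along a thin ferromagnetic strip is reversed, the magnetization buckles into an array of domains called the concertina pattern. Starting from three-dimensional micromagnetics, Cantero-\'Alvarez, Otto and Steiner \cite{COS} derived a reduced energy for its transverse component $m$. We normalize it as
\begin{align}\label{eq:OS}
\mathcal E(m)=\int (\partial_1 m)^2+\frac12\int\Big||\partial_1|^{-\frac12}\Big(\partial_2m-\partial_1\frac{m^2}2\Big)\Big|^2-\he\int m^2 .
\end{align}
Here $m$ is $L$-periodic in $x_1$ and vanishes on the edges $x_2=0,1$. The three terms are the exchange, stray-field and Zeeman energies.

For large external fields $\he$, the magnetization develops transition layers with logarithmic tails, the N\'eel walls. \emph{Domain theory} replaces them by lines, and $m$ by a piecewise constant weak solution of Burgers' equation. Each line costs an amount proportional to the fourth power of the jump across it. Otto and Steiner \cite{OS} derived this description heuristically, and proved that it predicts the right orders of magnitude. In particular the minimal energy per unit length is of order $-\he^3\log^2\he$ when $L\gtrsim\he\log\he$. Their estimates leave open whether domain theory is asymptotically exact.

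To formulate this question, fix $\ell>0$ and set
\begin{align*}
A=\he\log\he,\quad L=\ell A,\quad \e=\frac6{\he A^2},\quad m(x_1,x_2)=-A\,u(x_2,x_1/A).
\end{align*}
We write $u=u(t,x)$ with $x\in\T=\R/\ell\Z$, and extend $u$ by zero for $t\notin(0,1)$. Since $|\log\e|=(3+o(1))\log\he$, we find
\begin{align}
&\frac{\mathcal E(m)}{\he A^3}=\frac{1+o(1)}6\,E_\e(u)-\iint u^2,\label{eq:resc}\\
&E_\e(u)=\e\iint u_x^2+|\log\e|\iint\Big||\partial_x|^{-\frac12}\Big(u_t+\partial_x\frac{u^2}2\Big)\Big|^2.\label{eq:E}
\end{align}
We set $E_\e(u)=+\infty$ unless $u\in L^2(\R;H^1(\T))$ vanishes for $t\notin(0,1)$ and the distribution $u_t+\partial_x(u^2/2)$ belongs to $L^2(\R;\dot H^{-1/2}(\T))$. This encodes the boundary condition.

The closest results concern the thin-film energy of unit vector fields. There, the straight N\'eel wall is asymptotically optimal under two-dimensional perturbations \cite{DKO,IO}. Moreover, bounded sequences are compact and zero-energy states are rigid \cite{IO}, and the one-dimensional $\Gamma$-limit is known \cite{I}. We are not aware of a description of general limit states, or of a two-dimensional $\Gamma$-limit, for that energy or for \eqref{eq:E}.

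More is known for local models such as the Aviles--Giga functional, where small jumps have a cubic cost. Entropies and kinetic formulations then give the structure and regularity of limit states \cite{DO,GL,M1,M2,AMT}, and sharp upper bounds for $BV$ states were obtained in \cite{CD,P}. A quartic cost does not control entropy productions, see Remark~\ref{r:ex}.

\subsection{Main results}

Let $\A$ be the set of $u\in L^4(\R\times\T)$ which vanish for $t\notin(0,1)$, solve $u_t+\partial_x(u^2/2)=0$ in $\mathcal D'(\R\times\T)$, and satisfy
\begin{align*}
[u]^4:=\sup_{r>0}\frac1r\iint|u(t,x+r)-u(t,x)|^4\,dx\,dt<\infty.
\end{align*}
Let $J(t)$ be the set of $x\in\T$ at which the limits $u^\pm=\lim_{r\downarrow0}\fint_0^ru(t,x\pm y)\,dy$ exist and differ. The energy of domain theory is
\begin{align*}
E_0(u)=\frac\pi{64}\int_0^1\sum_{x\in J(t)}|u^+-u^-|^4\,dt\quad\text{if }u\in\A,\qquad E_0(u)=+\infty\quad\text{otherwise}.
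\end{align*}

\begin{thm}\label{t:main}
As $\e\to0$, sequences with bounded energy $E_\e$ are precompact in $L^2(\R\times\T)$, and $E_\e$ $\Gamma$-converges to $E_0$ in $L^2(\R\times\T)$.
\end{thm}

The second result describes the limit space. We call $u\in\A$ \emph{polygonal} if it is constant on each cell of a finite partition of $[0,1]\times\T$ into polygons. These are the states considered in domain theory.

\begin{thm}\label{t:main2}
Let $u\in\A$.
\begin{enumerate}
\item There are countably many $H^1$ curves $\gamma_i$ such that, for a.e.\ $t$, the set $J(t)$ is contained in $\{\gamma_i(t)\}_i$. At these points $u^\pm$ are strong traces, and $\dot\gamma_i=(u^++u^-)/2$.
\item We have $[u]^4\lesssim E_0(u)\lesssim[u]^4$.
\item There are polygonal states $u_n\to u$ in $L^2$ with $E_0(u_n)\to E_0(u)$.
\end{enumerate}
\end{thm}

As a consequence, the scaling law of \cite{OS} becomes an exact asymptotic formula.

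\begin{cor}\label{c:min}
Let $L=\ell\,\he\log\he$ with $\ell>0$ fixed. Then
\begin{align*}
\lim_{\he\to\infty}\frac{\inf\mathcal E}{L\,\he^3\log^2\he}=\frac1\ell\min_{u\in\A}\Big(\frac16E_0(u)-\iint u^2\Big)\in(-\infty,0).
\end{align*}
The minimum equals the infimum over polygonal states. Along subsequences, rescaled almost minimizers of $\mathcal E$ converge in $L^2$ to minimizers of the limit problem.
\end{cor}

\begin{rem}\label{r:ex}
The $x$-derivative $u_\diamond$ of $\max(-1,\min(0,2\dist(x,\Z)-2t))$ is a polygonal state of period $1$. Its rescaling $a\,u_\diamond(t/T,x/(aT))$, with $\ell/(aT)\in\mathbb N$, lasts for a time $T$. It has energy $E_0\sim\ell a^3$, and its entropy production has total variation $\sim\ell a^2$. Concatenate such patterns with $a_n=n^{-1/2}$ and $\sum T_n\le1$. By Theorem~\ref{t:main2}(2), applied to finite concatenations, the result belongs to $\A$. Its entropy production is not a finite measure.
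\end{rem}

\begin{rem}
We do not compute the minimum in Corollary~\ref{c:min}. We also do not treat the energy of unit vector fields, where winding creates further difficulties.
\end{rem}

\subsection{Strategy of proof}

\subsubsection{A basic geometric argument}

Write $u=h_x$ and $h_t+h_x^2/2=f$, so that the stray-field term is $|\log\e|\int\|f\|_{\dot H^{1/2}}^2dt$. Suppose that $u$ is smooth. Its trajectories $\dot\gamma=u(t,\gamma)$ never cross, and they are straight wherever $f$ vanishes. So two trajectories which approach each other quickly have to bend, and this requires $f$ to be large along one of them. A point has $H^{1/2}$-capacity $\pi/|\log\e|$ at resolution $\e$. Hence the energy controls $f$ on curves, with a sharp constant. The use of flow lines together with a logarithmic estimate of this kind goes back to \cite{DKO,IO}.

\subsubsection{A quantitative version}

We follow the idea by which Lamy and Marconi \cite{LM} proved the stability of the vortex. They represent a limit state by a family of trajectories, each of which pays for its deviation from a straight line. They identify configurations in which the trajectories cannot all be straight, and add up the costs by a covering argument.

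Their representation, due to Marconi \cite{M1}, rests on the kinetic formulation. We replace it by an ordered family of curves, in which the cost of bending is a defect in the Hopf--Lax formula. The central estimate is Proposition~\ref{p:gap}, which bounds the distribution function of the gap between the forward and backward Hopf--Lax evolutions. The difficulty is that many trajectories may pay with the same wall. We show that this forces a stronger defect at a larger scale, and iterate.

\subsubsection{Polygonal states}

The gap also bounds the cost of joining two regularized time slices of $h$ by a polygonal solution. This gives polygonal approximations whose energy is locally comparable to $E_0(u)$. A local modification near the main walls then produces the sharp constant. For polygonal states, a single convolution kernel generates the optimal profile of all walls at once.

\subsection{Plan of the article}

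Section~\ref{s:lag} constructs the Lagrangian representation, and Section~\ref{s:gap} contains the estimate on the gap. Section~\ref{s:struct} deals with traces and with the lower bound. Polygonal approximations are built in Section~\ref{s:poly}. The main results are proved in Section~\ref{s:proof}.

\subsection{Notations}

The symbols $\lesssim$ and $\sim$ involve absolute constants, while $C$ may depend on the data. Functions on $\T$ are identified with periodic functions on $\R$. Curves take values in $\R$, and $\dist$ is the distance on $\T$. We write $\Delta_rh(x)=h(x+r)+h(x-r)-2h(x)$ and
\begin{align*}
S_T\varphi(x)=\inf_{y\in\R}\Big(\varphi(y)+\frac{|x-y|^2}{2T}\Big),\qquad S_T^-\varphi(x)=\sup_{y\in\R}\Big(\varphi(y)-\frac{|x-y|^2}{2T}\Big).
\end{align*}
The \emph{potential} of $u\in\A$ is $h=-\frac12\int_0^tu^2\,ds$. It satisfies $h_x=u$, vanishes for $t\le0$, and equals a constant $h(1)$ for $t\ge1$. Moreover
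\begin{align}\label{eq:L2}
\iint u^2=-2\ell\,h(1).
\end{align}
For $Z\subset\R\times\T$, we denote by $E_0(u;Z)$ or $E_0(h;Z)$ the energy of the jumps located in $Z$, and by $Z_t$ the slice of $Z$ at time $t$.

\section{Lagrangian representation}\label{s:lag}

Let $h$ be a continuous function on $\R\times\T$ which vanishes for $t\le0$, is constant for $t\ge1$, and satisfies
\begin{align}\label{eq:sub}
h(t,x)-h(s,y)\le\frac{|x-y|^2}{2(t-s)}\qquad\text{for all }s<t\text{ and }x,y\in\R.
\end{align}
The \emph{defect} of an $H^1$ curve $\gamma$ on $I=[s,t]$ is
\begin{align*}
\delta_\gamma(I)=\frac12\int_I\dot\gamma^2-h(t,\gamma(t))+h(s,\gamma(s)).
\end{align*}
It is additive in $I$. By \eqref{eq:sub} it controls the bending of $\gamma$:
\begin{align}\label{eq:bend}
\frac12\int_I\Big|\dot\gamma-\fint_I\dot\gamma\Big|^2\le\delta_\gamma(I).
\end{align}

\begin{definition}\label{d:lag}
A Lagrangian representation of such a function $h$ consists of the following.
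\begin{enumerate}
\item A totally ordered family $\C$ of curves $\gamma\colon\R\to\R$, called trajectories, with $\sup_{\C}\int\dot\gamma^2<\infty$. They are constant for $t\le0$ and for $t\ge1$. The family is closed under uniform limits and under translations by $\ell\Z$, and every point $(t,x)$ lies on a trajectory.
\item Trajectories $\gamma_i\in\C$ and Borel functions $g_i\ge0$ supported in $[0,1]$, $i\ge1$, such that $G=\sum_ig_i^2\in L^1(\R)$ and
\begin{align}\label{eq:def}
\delta_\gamma(I)\le\int_Ig(t,\gamma(t))\,dt\qquad\text{for all }\gamma\in\C\text{ and all }I.
\end{align}
Here $g(t,x)=\sup\{g_i(t)\colon\gamma_i(t)=x\bmod\ell\}$, with $\sup\emptyset=0$.
\end{enumerate}
\end{definition}

We obtain such representations as limits of flows. Consider functions $h_k$ which vanish for $t\le0$, are constant for $t\ge1$, and satisfy $\partial_t\partial_x^jh_k\in L^1(\R;L^\infty(\T))$ for all $j\geq0$. Set $u_k=\partial_xh_k$ and $F_k=\partial_th_k+u_k^2/2$. We call $(h_k)$ \emph{admissible} if there are functions $m_k\ge0$, supported in $[0,1]\times\T$ and bounded in $L^1$, such that for every $\delta\in(0,\ell/2)$
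\begin{align}\label{eq:adm}
|F_k(t,x)|\le\Big(\int_{x-\delta}^{x+\delta}m_k(t,y)\,dy\Big)^{\frac12}+e_{k,\delta}(t),\qquad\lim_{k\to\infty}\|e_{k,\delta}\|_{L^1(\R)}=0.
\end{align}

\begin{prop}\label{p:lag}
Let $(h_k)$ be admissible. Along a subsequence, $h_k$ converges uniformly to a function $h$ which has a Lagrangian representation with $\int G\le\liminf\iint m_k$. Moreover $F_k\to0$ in $L^1$, $u_k\rightharpoonup h_x$ in $L^2$, and $\iint u_k^2\to-2\ell h(1)$.
\end{prop}

\begin{proof}
\textbf{Step 1.} Compactness. Along any $H^1$ curve we have
\begin{align}\label{eq:chain}
\frac d{dt}h_k(t,\gamma)=\frac12\dot\gamma^2-\frac12\big(\dot\gamma-u_k(t,\gamma)\big)^2+F_k(t,\gamma).
\end{align}
By \eqref{eq:adm}, $\omega_k(I)=\int_I\|F_k\|_\infty\,dt$ satisfies $\omega_k(I)\le C|I|^{1/2}+o(1)$, uniformly in $I$. Let $\C_k$ be the family of integral curves of $u_k$, which is totally ordered. Applying \eqref{eq:chain} to $\gamma\in\C_k$ and to a constant curve gives
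\begin{align}\label{eq:H1}
\frac12\int\dot\gamma^2-\omega_k([0,1])\le h_k(1)\le\omega_k([0,1]).
\end{align}
So $\int\dot\gamma^2\le C$.

Let $\gamma\in\C_k$ pass through $(t,x)$, let $T\le1$, and set $y=\gamma(t-T)$ and $I=[t-T,t]$. Then $|x-y|\le C\sqrt T$. Applying \eqref{eq:chain} to $\gamma$ and to segments, we get for $|x'-x|\le T$
\begin{align*}
&h_k(t,x')-h_k(t,x)\le\frac{|x'-y|^2-|x-y|^2}{2T}+2\omega_k(I)\le C\sqrt T+o(1),\\
&h_k(t-T,y)-\omega_k(I)\le h_k(t,x)\le h_k(t-T,x)+\omega_k(I).
\end{align*}
Thus the $h_k$ have a common modulus of continuity, up to errors $o(1)$.

We extract a subsequence along which $h_k\to h$ uniformly, and $m_k$ converges weakly to a measure $\mu$ of mass $\liminf\iint m_k$. We may also assume that the compact sets $\{\gamma\in\C_k\colon\gamma(0)\in[0,\ell]\}\subset C([0,1])$ converge in the Hausdorff distance. The $\ell\Z$-translates of their limit form a family $\C$ as in Definition~\ref{d:lag}(1).

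\medskip\noindent\textbf{Step 2.} The defect. Suppose that $\gamma^k\to\gamma$ uniformly on a compact interval $I$. We use \eqref{eq:adm} and Cauchy--Schwarz, and let $k\to\infty$ and then $\delta\to0$. This gives
\begin{align}\label{eq:graph}
\limsup_k\int_I|F_k(t,\gamma^k(t))|\,dt\le\big(|I|\,\mu(\gr\gamma|_I)\big)^{\frac12}.
\end{align}
All but countably many horizontal translates of a given segment are $\mu$-negligible. So \eqref{eq:chain}, \eqref{eq:graph} and the continuity of $h$ imply \eqref{eq:sub}. For $\gamma\in\C$, the same formulas and the lower semicontinuity of $\int\dot\gamma^2$ give $\delta_\gamma(I)\le(|I|\mu(\gr\gamma|_I))^{1/2}$.

Write $\mu=\mu_t\otimes dt+\mu^s$, where the time marginal of $\mu^s$ is singular. By differentiation of measures, $\delta_\gamma$ is absolutely continuous with density at most $\mu_t(\{\gamma(t)\})^{1/2}$. Choose a sequence $\gamma_i\in\C$ which maximizes the $\mu$-measure of $\Sigma=\bigcup_i\gr\gamma_i$. Then $\mu(\gr\gamma\setminus\Sigma)=0$ for all $\gamma\in\C$. Set $g_i(t)=\mu_t(\{\gamma_i(t)\})^{1/2}$ if $\gamma_i(t)\ne\gamma_j(t)\bmod\ell$ for all $j<i$, and $g_i(t)=0$ otherwise. Then \eqref{eq:def} holds, and $\int G\le\mu(\R\times\T)$.

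\medskip\noindent\textbf{Step 3.} By \eqref{eq:adm} we have $\limsup\iint|F_k|\le C\sqrt\delta$ for every $\delta$, so $F_k\to0$ in $L^1$. The remaining claims follow from
\begin{align}\label{eq:mass}
\iint u_k^2=-2\ell h_k(1)+2\iint F_k.
\end{align}
\end{proof}

We need two kinds of admissible sequences. Below, the superscript $\rho$ denotes convolution in $x$ with a standard mollifier supported in $[-\rho,\rho]$.

\begin{lem}\label{l:adm}
\begin{enumerate}
\item Let $\e_k\to0$ and $\sup_kE_{\e_k}(v_k)<\infty$. There is an admissible sequence with $u_k-v_k\to0$ in $L^2$ and $\pi\iint m_k\le E_{\e_k}(v_k)+o(1)$.
\item If $u\in\A$, its potential is continuous and has a Lagrangian representation with
\begin{align*}
\int G\lesssim\limsup_{r\to0}\frac1r\iint|u(t,x+r)-u(t,x)|^4.
\end{align*}
\item For small $\e$ and any $v$ of finite energy, $\iint v^2\le C\big(E_\e(v)^{1/2}+E_\e(v)/|\log\e|\big)$, with $C=C(\ell)$.
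\end{enumerate}
\end{lem}

\begin{proof}
Let $E=E_\e(v)<\infty$ and $\Lambda=|\log\e|$. Write $v_t+\partial_x(v^2/2)=f_x$ with $\int_\T f\,dx=0$, and set $h=\int_0^t(f-v^2/2)\,ds$. Then $h_x=v$ and $\Lambda\int\|f\|^2_{\dot H^{1/2}}dt\le E$. With $\rho=\e/\Lambda$ we have
\begin{align*}
\partial_th^\rho+\frac12(v^\rho)^2=f^\rho-\frac12V,\qquad V=(v^2)^\rho-(v^\rho)^2.
\end{align*}
Since $0\le V\le2\rho\|v_x(t)\|_{L^2}^2$, both $\int\|V\|_\infty dt$ and $\iint|v-v^\rho|^2$ are $\lesssim E/\Lambda$.

Let $\tilde f$ be the harmonic extension of $f(t,\cdot)$ to $\T\times(0,\infty)$, so that $\int|\nabla\tilde f|^2=\|f\|^2_{\dot H^{1/2}}$. Let $\bar f(r)$ be its average on the half-circle of radius $r$ centered at $(x,0)$. Cauchy--Schwarz in polar coordinates gives
\begin{align*}
|\bar f(\rho)-\bar f(\delta)|^2\le\frac{\log(\delta/\rho)}\pi\int_{x-\delta}^{x+\delta}\int_0^\infty|\nabla\tilde f|^2.
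\end{align*}
The trace and Poincar\'e inequalities give $|f^\rho(x)-\bar f(\rho)|+|\bar f(\delta)|\le C(\delta,\ell)\|f\|_{\dot H^{1/2}}$. The constant does not depend on $\rho$, by scale invariance. Hence \eqref{eq:adm} holds for $h^\rho$, with
\begin{align*}
m(t,x)=\frac{\log(\ell/\rho)}\pi\int_0^\infty|\nabla\tilde f(t,x,z)|^2dz,\qquad\|e_\delta\|_{L^1}\le C(\delta,\ell)\Big(\sqrt{E/\Lambda}+E/\Lambda\Big).
\end{align*}
This proves (1). Combined with \eqref{eq:H1} and \eqref{eq:mass}, it also proves (3).

For (2), take $h_k=h^{\rho}$ with $\rho=\rho_k\to0$. Then $F_k=-\frac12((u^2)^\rho-(u^\rho)^2)$. By Jensen's inequality, \eqref{eq:adm} holds for large $k$ with $e_{k,\delta}=0$ and
\begin{align*}
m_k(t,x)=C\rho^{-2}\int_{-2\rho}^{2\rho}|u(t,x+z)-u(t,x)|^4dz.
\end{align*}
We conclude by Proposition~\ref{p:lag}.
\end{proof}

\section{Estimate of the Hopf--Lax gap}\label{s:gap}

In this section $h$ has a Lagrangian representation and $u=h_x\in L^2$. We define the \emph{gap}
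\begin{align*}
\Gamma_T(t,\cdot)=S_Th(t-T)-S_T^-h(t+T).
\end{align*}
By \eqref{eq:sub}, we have $S_T^-h(t+T)\le h(t)\le S_Th(t-T)$, and these bounds become wider as $T$ grows. For every curve $\gamma$ through $(t,x)$,
\begin{align}\label{eq:gap}
\Gamma_T(t,x)\le\delta_\gamma([t-T,t+T]),\qquad|\Delta_rh(t,x)|\le\frac{r^2}T+2\Gamma_T(t,x).
\end{align}
The first inequality follows by using $\gamma(t\pm T)$ as competitors. The second follows from $\Delta_rS_T\varphi\le r^2/T$ and $\Delta_rS_T^-\varphi\ge-r^2/T$.

The following estimate decomposes the gap along the curves $\gamma_i$. Set
\begin{align*}
P(g,a)=a^2g\,\mathbf 1_{g>a^2/128},\qquad\text{so that}\qquad\sum_{a\in2^\Z}P(g,a)\lesssim g^2.
\end{align*}

\begin{prop}\label{p:gap}
For all $t\in\R$, $a,T>0$ and Borel sets $X\subset\T$,
\begin{align*}
a^3\big|\{x\in X\colon\Gamma_T(t,x)>a^2T\}\big|\lesssim T\sum_{k\ge0}32^{-k}\sum_{i\in I_k}\fint_{t-2^kT}^{t+2^kT}P(g_i(s),4^ka)\,ds,
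\end{align*}
where $I_k=\{i\colon\dist(\gamma_i(t),X)<8^{k+1}aT\}$.
\end{prop}

Let $\gamma_{t,x}$ be the largest trajectory through $(t,x)$. The map $(t,x,s)\mapsto\gamma_{t,x}(s)$ is upper semicontinuous, hence Borel. Set $g^R(s,y)=\sup_{|z-y|\le R}g(s,z)$ and
\begin{align*}
B(R,T)=\Big\{(t,x)\colon\int_{t-T}^{t+T}g^R(s,\gamma_{t,x}(s))\,ds>\frac{R^2}{32T}\Big\}.
\end{align*}
Outside this set, the basic geometric argument prevents trajectories from converging.

\begin{lem}\label{l:geom}
Let $(t,x)\notin B(R,2T)$ and $\gamma=\gamma_{t,x}$. If $\tilde\gamma\in\C$ satisfies $|\tilde\gamma(s_0)-\gamma(s_0)|\le R/8$ for some $s_0\in[t-T,t+T]$, then $|\tilde\gamma(t)-x|<R$.
\end{lem}

\begin{proof}
Since $\C$ is ordered, $d=|\tilde\gamma-\gamma|$ equals $\pm(\tilde\gamma-\gamma)$ with a fixed sign. Assume that $d(t)\ge R$ and, by symmetry, that $s_0<t$. Let $s_1\le t$ be the first time after $s_0$ at which $d=R$. Let $s_2$ be the last time in $[s_0-T,s_0]$ at which $d=R$, or $s_2=s_0-T$ if there is none.

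On $I=[s_2,s_1]$ we have $d\le R$. So both curves have defect at most $R^2/(64T)$ on $I$, by \eqref{eq:def}. Since $|I|\le2T$, \eqref{eq:bend} shows that each stays within $R/8$ of its chord. Therefore $d$ stays within $R/4$ of its own chord on $I$.

That chord is at least $R/2$ at $s_0$. Indeed, either $d(s_2)=d(s_1)=R$, or else $d(s_2)\ge0$, $d(s_1)=R$ and $s_0-s_2\ge s_1-s_0$. Hence $d(s_0)\ge R/4$, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:gap}]
Set $T_k=2^kT$, $a_k=4^ka$ and $r_k=a_kT_k=8^kaT$. Let $B_k$ be the slice of $B(r_k,T_k)$ at time $t$. By \eqref{eq:gap} and \eqref{eq:def}, the set to be estimated lies in $X\cap B_0$. For large $k$ the set $B_k$ is empty, because $g^R\le\sqrt G\in L^1$ and $r_k^2/T_k\to\infty$.

Let $x\in B_k\setminus B_{k+1}$. In the integral defining $B_k$, the values $g^{r_k}\le a_k^2/128$ contribute at most $a_k^2T_k/64$. Therefore
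\begin{align*}
\frac{a_k^2T_k}{64}\le\sum_i\int_{t-T_k}^{t+T_k}g_i(s)\,\mathbf 1_{g_i(s)>a_k^2/128}\,\mathbf 1_{\dist(\gamma_{t,x}(s),\gamma_i(s))\le r_k}\,ds.
\end{align*}
By Lemma~\ref{l:geom} with $R=8r_k$, the last indicator vanishes unless $\dist(x,\gamma_i(t))<8r_k$. Integrating in $x$, we obtain
\begin{align*}
|X\cap B_k\setminus B_{k+1}|\lesssim\frac{r_k}{a_k^4}\sum_{i\in I_k}\fint_{t-T_k}^{t+T_k}P(g_i(s),a_k)\,ds.
\end{align*}
It remains to sum over $k$, using $a^3r_k/a_k^4=32^{-k}T$.
\end{proof}

We shall sum this estimate over $a\in2^\Z$ in two ways: at fixed $T$, and at fixed $r=aT$. The first gives
\begin{align}\label{eq:cT}
c_T(t;X):=T^{-\frac52}\int_X\Gamma_T(t,x)^{\frac32}dx\lesssim\sum_{k\ge0}32^{-k}\fint_{t-2^kT}^{t+2^kT}G.
\end{align}

\begin{cor}\label{c:reg}
With $M=\int G$, we have $[u]^4\lesssim M$ and $\iint u^6\lesssim\ell^{1/3}M^{5/3}$. In Proposition~\ref{p:lag}, $u_k$ converges strongly in $L^2$, and its limit belongs to $\A$.
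\end{cor}

\begin{proof}
By \eqref{eq:gap}, the inequality $|\Delta_rh|>3ar$ implies $\Gamma_T>a^2T$ for $T=r/a$. So Proposition~\ref{p:gap} gives $\iint|\Delta_rh/r|^4\lesssim rM$. Also $\Gamma_T\le(2TM)^{1/2}$, and optimizing \eqref{eq:gap} in $T$ gives $|\Delta_rh|\lesssim r^{2/3}M^{1/3}$. Hence $\iint|\Delta_rh/r|^6\lesssim r^{1/3}M^{5/3}$.

The averages $u_r(x)=(h(x+r)-h(x))/r$ tend to $u$ as $r\to0$, and satisfy $u_\ell=0$ and
\begin{align}\label{eq:tel}
2\big(u_{2r}(x)-u_r(x)\big)=u_r(x+r)-u_r(x)=\Delta_rh(x+r)/r.
\end{align}
Summing over dyadic scales gives $\|u-u_r\|_{L^4}\lesssim(rM)^{1/4}$, and then both estimates.

Next, $S_s\varphi$ is the viscosity solution of $h_s+h_x^2/2=0$ with initial value $\varphi$, and the $L^2$ norm of its derivative is nonincreasing. Thus $\int_\T(\varphi-S_T\varphi)\le\frac T2\int_\T|\varphi'|^2$, and
\begin{align*}
-\ell h(1)=\frac1T\iint\big(h(t-T)-h(t)\big)\le\frac12\iint u^2+\frac1T\iint\Gamma_T.
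\end{align*}
The last term is $O(T^{2/3})$, by \eqref{eq:cT} and H\"older's inequality. So in Proposition~\ref{p:lag} we have $\lim\iint u_k^2\le\iint u^2$, and the convergence is strong. Since $F_k\to0$, the limit solves Burgers' equation.
\end{proof}

\section{Traces and lower bound}\label{s:struct}

Let $u\in\A$, and fix any Lagrangian representation of its potential $h$. For integers $N,i\geq1$ and numbers $b,\delta\in2^\Z$, set
\begin{align*}
G_N=\sum_{j>N}g_j^2,\qquad G^b=\sum_jg_j^2\,\mathbf 1_{g_j>b^2/128},\qquad G_{i,\delta}=\sum_jg_j^2\,\mathbf 1_{0<\dist(\gamma_j,\gamma_i)\le\delta}.
\end{align*}
Where $G$ is finite, these tend to $0$ as $N\to\infty$, $b\to\infty$ and $\delta\to0$ respectively. We call $t_0$ \emph{regular} if the following hold:
\begin{itemize}
\item $t_0$ is a Lebesgue point of $G$ and of all these functions. In particular $\sup_{r>0}\fint_{t_0-r}^{t_0+r}G<\infty$.
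\item For each $i$, the functions $\gamma_i$ and $t\mapsto h(t,\gamma_i(t))$ are differentiable at $t_0$, and
\begin{align}\label{eq:d}
0\le d_i:=\frac12\dot\gamma_i^2-\frac d{dt}h(t,\gamma_i(t))\le g(t_0,\gamma_i(t_0))\qquad\text{at }t=t_0.
\end{align}
\end{itemize}
By \eqref{eq:def}, almost every time is regular.

Given a regular time $t_0$ and an index $i$, let $x_0=\gamma_i(t_0)$, $p=\dot\gamma_i(t_0)$ and
\begin{align}\label{eq:blow}
h_\rho(t,y)=\frac{h(t_0+\rho t,x_0+\rho(pt+y))-h(t_0,x_0)}\rho-py-\frac{p^2t}2.
\end{align}
This transformation preserves the equation $h_t+h_x^2/2=0$ and the inequality \eqref{eq:sub}. It divides defects, gaps and the energy $E_0$ by $\rho$.

\begin{prop}\label{p:trace}
Let $t_0$ be regular.
\begin{enumerate}
\item The set $J(t_0)$ is contained in $\{\gamma_i(t_0)\}_i$.
\item For each $i$ there are $a^\pm$ with $|a^\pm|^2=2d_i$ such that, as $\rho\to0$, $h_\rho$ converges locally uniformly to the function $W$ given by $W(t,y)=a^\pm y-d_it$ for $\pm y\ge0$. Moreover $\partial_yh_\rho\to\partial_yW$ in $L^6_{\mathrm{loc}}$.
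\end{enumerate}
In particular $E_0(u)\le\pi\int G$.
\end{prop}

\begin{proof}
\textbf{Step 1.} Suppose that $x$ differs from all $\gamma_i(t_0)$ modulo $\ell$. For each $N$, a trajectory through $(t_0,x)$ avoids $\gamma_1,\dots,\gamma_N$ for a short time. So its defect on $[t_0-T,t_0+T]$ is at most $2T(G_N(t_0)^{1/2}+o(1))$. As $N$ is arbitrary, this defect is $o(T)$. By \eqref{eq:gap} we get $\Delta_rh(t_0,x)=o(r)$, which proves (1).

\medskip\noindent\textbf{Step 2.} Compactness of $h_\rho$. Here $t$ ranges in an arbitrary bounded interval, on which the constants depend. The rescaled curve $\gamma_i$ tends to $0$, and along it $h_\rho$ tends to $-d_it$. Comparing with its points at times $t\pm2$, we obtain $|h_\rho(t,y)|\le C+y^2/3$ from \eqref{eq:sub}.

The rescaled trajectories satisfy $\delta_\gamma(I)\le C|I|^{1/2}$. If $|I|=1$ and $\gamma$ is bounded at one end of $I$, it follows that $\frac12\int_I\dot\gamma^2\le C+\frac25\int_I\dot\gamma^2$. So the trajectories through a bounded set are bounded in $H^1_{\mathrm{loc}}$. As in Step 1 of the proof of Proposition~\ref{p:lag}, the functions $h_\rho$ are locally equicontinuous.

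\medskip\noindent\textbf{Step 3.} Identification of the limit. Any cluster point $W$ satisfies \eqref{eq:sub} and $W(t,0)=-d_it$. Each point $(t_1,y_1)$ with $y_1>0$ lies on a limit $\gamma$ of rescaled trajectories. On a compact interval where $\gamma>0$, its defect is at most $CG_{i,\delta}(t_0)^{1/2}$ for every $\delta$, hence zero. By \eqref{eq:bend}, $\gamma$ is affine as long as it is positive. Let $q$ be its slope near $t_1$.

If $q>0$, then $\gamma$ vanishes at time $t_2=t_1-y_1/q$. We have
\begin{align*}
W(t_1,y_1)\le-d_is+\frac{y_1^2}{2(t_1-s)}\quad\text{for }s<t_1,\qquad\text{with equality at }s=t_2.
\end{align*}
Differentiating in $s$ gives $q^2=2d_i$, and then $W(t_1,y_1)=qy_1-d_it_1$. The case $q<0$ is symmetric. If $q=0$, then $W(\cdot,y_1)$ is constant on $\R$. Comparison with the axis through \eqref{eq:sub} forces $d_i=0$ and $W(\cdot,y_1)=0$.

Thus $W+d_it=\pm\sqrt{2d_i}\,y$ on $\{y>0\}$, with a fixed sign by continuity. The same holds on $\{y<0\}$. There are finitely many possible cluster points and $\rho\mapsto h_\rho$ is continuous, so the whole family converges.

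\medskip\noindent\textbf{Step 4.} Convergence of derivatives. We repeat the proof of Corollary~\ref{c:reg} for $h_\rho$ on a bounded set $Q$, with $r\le1$. The levels $a\le r$ contribute at most $Cr^4$ to $\iint_Q|\Delta_rh_\rho/r|^4$. For $a>r$ we have $T=r/a<1$. So the $k$-th term in Proposition~\ref{p:gap} only involves rescaled times $|s|\le C2^k$, over which $G$ has integral at most $C2^k$. Hence $\iint_Q|\Delta_rh_\rho/r|^4\le Cr$.

Taking $T=r^{4/3}$ in \eqref{eq:gap} gives $|\Delta_rh_\rho|\le Cr^{2/3}$ on $Q$. By \eqref{eq:tel}, the function $\partial_yh_\rho$ differs from its average at scale $r$ by at most $Cr^{1/18}$ in $L^6(Q)$, uniformly in $\rho$. For fixed $r$ these averages converge uniformly as $\rho\to0$. This proves (2).

\medskip

Finally, $u^\pm=p+a^\pm$ at $(t_0,x_0)$. At a jump we have $a^+=-a^-$, so $p=(u^++u^-)/2$ and $|u^+-u^-|^2=8d_i$. By \eqref{eq:d}, $\frac1{64}\sum_{J(t_0)}|u^+-u^-|^4\le G(t_0)$.
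\end{proof}

The function $g$ may be positive at points where $u$ has no jump. Such points are not seen by the gap.

\begin{prop}\label{p:conc}
For every closed set $Z\subset\R\times\T$,
\begin{align*}
\limsup_{T\to0}\int c_T(t;Z_t)\,dt\lesssim E_0(u;Z).
\end{align*}
\end{prop}

\begin{proof}
The right-hand side of \eqref{eq:cT} converges in $L^1(\R)$ as $T\to0$. By Fatou's lemma, it is enough to bound $\limsup_Tc_T(t;Z_t)$ at regular times $t$. Fix $N$ and a large $K\in2^\Z$. Let $X_i=\{x\colon\dist(x,\gamma_i(t))\le KT\}$ and $X=\T\setminus\bigcup_{i\le N}X_i$.

In Proposition~\ref{p:gap} for this set $X$, an index $i\le N$ belongs to $I_k$ only if $4^ka>2^{-k-3}K$. Summing over $a\in2^\Z$ and letting $T\to0$, we obtain
\begin{align*}
\limsup_{T\to0}c_T(t;X)\lesssim G_N(t)+\sum_{k\geq0}32^{-k}G^{2^{-k-3}K}(t).
\end{align*}
This tends to $0$ as $K,N\to\infty$.

If $\gamma_i(t)\notin Z_t$, then $X_i$ does not meet $Z_t$ for small $T$. Otherwise we use Proposition~\ref{p:trace} with $\rho=T$. The function $\Gamma_T(t,\gamma_i(t)+Ty)/T$ is bounded. By \eqref{eq:gap}, its upper limit is at most the defect, for $W$ on $[-1,1]$, of any straight line through $(0,y)$.

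If $W$ is affine, there is such a line with zero defect. If $W=\pm a|y|-a^2t/2$ with $a>0$, there is one with zero defect when $|y|\ge a$, and the vertical line always has defect $a^2$. In the first case $c_T(t;X_i)\to0$, and in the second $\limsup c_T(t;X_i)\le2a^4$. Summing over the distinct points $\gamma_i(t)\in Z_t$ concludes the proof.
\end{proof}

\section{Polygonal approximation}\label{s:poly}

By a \emph{polygonal solution} on a region we mean a continuous, piecewise affine function with finitely many pieces, each of which solves $h_t+h_x^2/2=0$. Maxima and minima of polygonal solutions are polygonal solutions.

\subsection{Approximation with comparable energy}

We first join two regular profiles at a cost controlled by their gap. Set $\beta=2^{-15}$.

\begin{lem}\label{l:join}
Let $\varphi_0,\varphi_1\in C^{1,1}(\T)$ satisfy $|\varphi_0''|,|\varphi_1''|\le\beta$. Assume that $D=S_1\varphi_0-\varphi_1$ satisfies $0<D\le(\ell/32)^2$, and let $H^+=S_t\varphi_0$ and $H^-=S^-_{1-t}\varphi_1$.

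For small $\lambda$ with $\ell/\lambda\in\mathbb N$, there is a polygonal solution $\tilde h$ on $[0,1]\times\T$ whose values at $t=0,1$ are the piecewise affine interpolants of $\varphi_0,\varphi_1$ on the grid $\lambda\Z$. As $\lambda\to0$, it satisfies $H^--o(1)\le\tilde h\le H^++o(1)$ and, for all Borel sets $X\subset\T$,
\begin{align*}
E_0(\tilde h;[0,1]\times X)\lesssim\int_{\dist(x,X)\le d_*}D^{\frac32}\,dx+o(1),\qquad d_*=\|\varphi_0'\|_\infty+16\|D\|_\infty^{\frac12}.
\end{align*}
\end{lem}

\begin{proof}
\textbf{Step 1.} By the method of characteristics, $H^\pm$ are classical solutions with $|H^\pm_{xx}|\le2\beta$. The characteristic flows between any two times in $[0,1]$ are $2$-Lipschitz. The difference $\Phi=H^+-H^-$ has derivative $\pm\Phi_x^2/2$ along the characteristics of $H^\pm$. So $\Phi\ge\min D>0$, and $\Phi$ is nondecreasing along the characteristics of $H^+$. From $\Phi>0$ and $|\Phi_{xx}|\le4\beta$ we get $\Phi_x^2\le8\beta\Phi$. Thus $\sqrt\Phi$ is $\frac1{128}$-Lipschitz in $x$.

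We approximate $H^+$ by front tracking \cite{D}. Extend each affine piece of the interpolant of $\varphi_0$ to an affine solution. Each corner then moves with the mean of the two adjacent slopes. Neighboring corners have relative speed at most $\beta\lambda$, so they do not meet before time $1$.

This defines a polygonal solution $H^+_\lambda$ with $\ell/\lambda$ jumps of size $O(\lambda)$, hence with energy $O(\lambda^3)$. Each piece moves with the corresponding characteristics of $H^+$, up to an error $O(\lambda)$. So $H^+_\lambda$ and its $x$-derivative converge u\-ni\-form\-ly to those of $H^+$. We define $H^-_\lambda$ in the same way, backward from $\varphi_1$.

\medskip\noindent\textbf{Step 2.} The function $b=8\sqrt D$ is $\frac1{16}$-Lipschitz. Choose a maximal family of points $x_j\in\T$ such that the intervals of center $x_j$ and radius $b_j/32$, where $b_j=b(x_j)$, are disjoint. The family is finite, and the intervals of radius $b_j/8$ cover $\T$.

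Let $y_j(t)$ be the characteristic of $H^+$ ending at $(1,x_j)$. Let $p_j$ be its slope, and let $P_j$ be the tangent plane to $H^+$ along it. Consider the tubes $\mathcal T_j=\{|x-y_j(t)|\le b_j\}$. If $\mathcal T_i$ meets $\mathcal T_j$, then $|x_i-x_j|\le2(b_i+b_j)$, so $b_i\sim b_j$. Hence each tube meets a bounded number of others.

In $\mathcal T_j$ we have $\sqrt\Phi\le b_j/7$. For small $\lambda$ it follows that
\begin{align}\label{eq:tube}
|H_\lambda^\pm-P_j|\le b_j^2/32,\qquad|\partial_xH^\pm_\lambda-p_j|\le b_j/8\qquad\text{in }\mathcal T_j.
\end{align}
Define in $\mathcal T_j$ the polygonal solution
\begin{align*}
V_j=P_j+b_j|x-y_j(t)|+\frac{b_j^2}8-\frac{b_j^2t}2,
\end{align*}
and set $V_j=+\infty$ elsewhere. By \eqref{eq:tube}, $V_j>H_\lambda^+$ at $t=0$ and on the sides of $\mathcal T_j$. Likewise $V_j(1,x)<H^-_\lambda(1,x)$ for $|x-x_j|\le b_j/8$. Since $H_\lambda^-<H_\lambda^+$ for small $\lambda$, the function
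\begin{align*}
\tilde h=\max\Big(H^-_\lambda,\,\min\big(H_\lambda^+,\min_jV_j\big)\Big)
\end{align*}
is a polygonal solution with the required bounds and boundary values.

\medskip\noindent\textbf{Step 3.} At a given time, a corner of $\tilde h$ is either a corner of $H_\lambda^\pm$ or a point at which $\tilde h=V_j$ for some $j$. In the second case it is the corner of $V_j$, or a point where $V_j$ crosses $H^\pm_\lambda$ or another $V_i$. By \eqref{eq:tube}, each branch of $V_j$ crosses each of $H_\lambda^\pm$ at most once.

So each $j$ accounts for a bounded number of corners, with jumps $\lesssim b_j$. Their energy is
\begin{align*}
\lesssim b_j^4\lesssim\int_{|x-x_j|\le b_j/32}D^{\frac32}\,dx.
\end{align*}
We sum over the tubes which meet $[0,1]\times X$.
\end{proof}

\begin{prop}\label{p:rough}
Let $u\in\A$ vanish for $t$ near $0$ and $1$, and let $Z\subset\R\times\T$ be closed. There are polygonal states $u_n$ whose potentials converge uniformly to $h$, such that $u_n\to u$ in $L^5$ and $\limsup E_0(u_n;Z)\lesssim E_0(u;Z)$.
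\end{prop}

\begin{proof}
Let $T$ be small and $\tau=T/\beta$. Consider the points $t_j\in[0,1]$ of a grid with mesh $T$, and the Lasry--Lions regularizations \cite{LL}
\begin{align*}
\varphi_j=S^-_\tau S_{2\tau}h(t_j-\tau).
\end{align*}
They satisfy $|\varphi_j''|\le1/\tau$, and hence $\|\varphi_j'\|_\infty\le CT^{-1/2}$. The first and the last of them are constant.

We use \eqref{eq:sub} and the elementary inequalities $S_\tau^-S_\tau\le\mathrm{id}$ and $S_\tau^-S_T\le S_TS_\tau^-$. They give
\begin{align*}
S_\tau^-h(t_j+\tau)\le\varphi_j\le S_T\varphi_{j-1}\le S_{\tau+T}h(t_j-\tau-T).
\end{align*}
Therefore $0\le S_T\varphi_{j-1}-\varphi_j\le\Gamma_{2\tau}(t_j,\cdot)\le C\sqrt T$.

Let $\eta>0$ be small. On each slab $[t_{j-1},t_j]$ we apply Lemma~\ref{l:join} to $\varphi_{j-1}-(j-1)\eta$ and $\varphi_j-j\eta$, after dividing time by $T$ and multiplying functions by $T$. This rescaling multiplies the energy by $T^3$, and gives $d_*\le C\sqrt T$. With the same $\lambda$ on all slabs, the pieces fit together. Extended by constants in time, they form the potential $\tilde h_T$ of a polygonal state $\tilde u_T$.

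For $\eta$ and then $\lambda$ small enough, we have $|\tilde h_T-h|\le\sup\Gamma_{2\tau}+T\to0$. Moreover, if $Z^\delta$ is the closed $\delta$-neighborhood of $Z$ and $T$ is small, then
\begin{align*}
E_0(\tilde u_T;Z)\lesssim T\sum_jc_{2\tau}(t_j;Z^\delta_{t_j})+T,\qquad E_0(\tilde u_T)\lesssim T\sum_jc_{2\tau}(t_j;\T)+T.
\end{align*}
We choose the position of the grid so that both sums are at most three times their averages over all positions. By Proposition~\ref{p:conc},
\begin{align*}
\limsup_{T\to0}E_0(\tilde u_T;Z)\lesssim E_0(u;Z^\delta),\qquad\limsup_{T\to0}E_0(\tilde u_T)\lesssim E_0(u).
\end{align*}
A diagonal argument in $\delta$ gives the energy estimate.

By \eqref{eq:L2}, uniform convergence of the potentials implies $u_n\to u$ in $L^2$. For a polygonal state, the upper limit in Lemma~\ref{l:adm}(2) is a multiple of $E_0$. So $(u_n)$ is bounded in $L^6$ by Corollary~\ref{c:reg}, and it converges in $L^5$.
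\end{proof}

\subsection{Straightening the main walls}

Let $a>0$, $\theta\in(0,1/4)$ and $W=\pm a|y|-a^2t/2$. Set
\begin{align*}
Q=\{|t|\le1,\ |y|\le a\theta/2\},\qquad O=\{|t|<1-2\theta,\ |y|<a\theta/16\}.
\end{align*}

\begin{lem}\label{l:lens}
There is $\zeta=\zeta(a,\theta)>0$ with the following property. Let $\tilde h$ be a polygonal solution on $Q$ such that $|\tilde h-W|\le\zeta$ and $\iint_Q|\tilde h_y-W_y|^5\le\zeta$. Then there is a polygonal solution $\hat h$, equal to $\tilde h$ near $\partial Q$, such that $|\hat h-\tilde h|\le1$ and
\begin{align*}
E_0(\hat h;Q)\le(1+\theta)E_0(W;Q)+E_0(\tilde h;Q\setminus O).
\end{align*}
\end{lem}

\begin{proof}
By the symmetry $h(t,y)\mapsto-h(-t,y)$, we may assume that $W=a|y|-a^2t/2$. Constants may depend on $a$ and $\theta$. Fix a Lipschitz function $\psi$ with $|\psi|\le\theta/8$, such that $\psi(\xi)=\theta/8$ for $|\xi|\le a(1-\theta)$ and $\psi(\xi)=-\theta/8$ for $|\xi|\ge a(1-\theta/2)$.

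Let $b>0$ be small and $\eta=b^2\theta/64$. The function $b^2(\psi(\xi)-\xi/(2a))$ has slope less than $b$ in modulus. So it is within $\eta$ of a sawtooth function $s$ with slopes $\pm b$ and $O(1/b)$ corners on $[-2a,2a]$. Set
\begin{align*}
U(t,y)=W(t,y)+s(|y|-at)-\frac{b^2t}2.
\end{align*}
This is a polygonal solution with $|U_y-W_y|=b$. It has one wall on $\{y=0\}$ and $O(1/b)$ walls with jump $2b$. Hence $E_0(U;Q)\le E_0(W;Q)+Cb$.

By construction, $U-W$ is within $\eta$ of $b^2\big(\psi(|y|-at)-|y|/(2a)\big)$. Therefore
\begin{align*}
U-W\le9\eta\ \text{ in }Q,\qquad U-W\le-7\eta\ \text{ on }\partial Q,\qquad U-W\ge5\eta\ \text{ in }O.
\end{align*}
Let $\zeta=\min(\eta,b^5)$. For $c\in(0,\eta)$, the function $\hat h=\max(\tilde h,U+c)$ equals $\tilde h$ near $\partial Q$ and equals $U+c$ in $O$. It satisfies $|\hat h-\tilde h|\le11\eta$.

For all but finitely many $c$, its walls are walls of $U$, walls of $\tilde h$ outside $O$, or parts of the level set $\{\tilde h-U=c\}$. By the one-dimensional coarea formula, the average over $c$ of the energy of the last kind is at most
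\begin{align*}
\frac\pi{64\eta}\iint_Q|\tilde h_y-U_y|^5\le\frac{Cb^5}\eta\le Cb^3.
\end{align*}
We conclude by choosing first $b$ small, and then $c$.
\end{proof}

\begin{prop}\label{p:dense}
For every $u\in\A$ there are polygonal states $u_n\to u$ in $L^2$ such that $\limsup E_0(u_n)\le E_0(u)$.
\end{prop}

\begin{proof}
The state $\kappa\,u(\frac12+\kappa(t-\frac12),x)$, $\kappa>1$, has energy $\kappa^3E_0(u)$ and tends to $u$ as $\kappa\to1$. So we may assume that $u$ vanishes for $t$ near $0$ and $1$.

Let $e_i(t)=\frac\pi{64}|u^+-u^-|^4(t,\gamma_i(t))$ if $\gamma_i(t)$ differs from the previous $\gamma_j(t)$ modulo $\ell$, and $e_i(t)=0$ otherwise. By Proposition~\ref{p:trace}, $E_0(u)=\sum_i\int e_i$. Fix $\theta\in(0,1/4)$. Choose compact sets $K_1,\dots,K_N\subset(0,1)$ such that $K_i$ consists of regular Lebesgue points of $e_i$ with $e_i>0$, and
\begin{align*}
\sum_{i\le N}\int_{K_i}e_i\ge E_0(u)-\theta.
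\end{align*}
The graphs of the $\gamma_i$ over the $K_i$ are disjoint compact subsets of $\R\times\T$.

For $t_0\in K_i$ and $\rho>0$, consider the parallelograms which correspond to $Q$ and $O$ under \eqref{eq:blow}. For all small $\rho\le\theta$, the following hold:
\begin{itemize}
\item $h_\rho$ satisfies the two closeness conditions of Lemma~\ref{l:lens} with $\zeta/2$, by Proposition~\ref{p:trace};
\item the smaller parallelogram contains the graph of $\gamma_i$ over $\{|t-t_0|<(1-2\theta)\rho\}$;
\item the integral of $e_i$ over this interval is at least $1-3\theta$ times both $2\rho e_i(t_0)$ and $\int_{t_0-\rho}^{t_0+\rho}e_i$.
\end{itemize}
We apply Vitali's covering theorem to each $K_i$, with radii so small that parallelograms attached to different $i$ do not meet. This gives finitely many disjoint parallelograms $Q_m\supset O_m$ in $(0,1)\times\T$, with parameters $(i_m,t_m,\rho_m)$, such that
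\begin{align*}
\sum_m2\rho_me_{i_m}(t_m)\le\frac{E_0(u)}{1-3\theta},\qquad E_0(u;Z)\le3\theta E_0(u)+2\theta,
\end{align*}
where $Z$ is the complement of $\bigcup_mO_m$.

Take the sequence $u_n$ given by Proposition~\ref{p:rough} for this set $Z$. For large $n$, Lemma~\ref{l:lens} applies to its potential in each $Q_m$. The modified state $\hat u$ is polygonal, its potential is within $2\theta$ of $h$, and
\begin{align*}
E_0(\hat u)\le(1+\theta)\sum_m2\rho_me_{i_m}(t_m)+E_0(u_n;Z)\le E_0(u)+C\theta\,(1+E_0(u)).
\end{align*}
We let $\theta\to0$. Convergence in $L^2$ follows from \eqref{eq:L2}.
\end{proof}

\section{Proof of the main results}\label{s:proof}

\subsection{The profile of the walls}

\begin{lem}\label{l:rec}
If $u$ is polygonal, there are $v_\e\to u$ in $L^2$ with $\limsup E_\e(v_\e)\le E_0(u)$.
\end{lem}

\begin{proof}
Let $\Lambda=|\log\e|$ and $R=\Lambda^{-3}$. Define
\begin{align*}
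\chi(x)=\min\Big(1,\frac{\log(1+x^2/\e^2)}{\log(1+R^2/\e^2)}\Big),\qquad\Theta=\operatorname{sign}(x)\sqrt\chi,\qquad K=\frac12\Theta'.
\end{align*}
Then $K$ is an even probability density supported in $[-R,R]$. From $\log(1+s)\ge s/(1+s)$ we get $K^2\lesssim\Lambda^{-1}(\e^2+x^2)^{-1}$, so $\e\|K\|_{L^2}^2\lesssim1/\Lambda$.

Let $v_\e=K*u$, the convolution being in $x$. Since $u(t,\cdot)$ is bounded in $BV$, the exchange energy is at most $C\e\|K\|_{L^2}^2\to0$. Moreover
\begin{align*}
\partial_tv_\e+\partial_x\frac{v_\e^2}2=f_x,\qquad f=\frac12\big(v_\e^2-K*u^2\big).
\end{align*}

Outside a set of times of measure at most $CR$, the jumps $x_j$ of $u(t,\cdot)$ are more than $2R$ apart. Denoting their sizes by $2a_j$, we then have
\begin{align*}
f=-\frac12\sum_ja_j^2\big(1-\chi(x-x_j)\big).
\end{align*}
We extend each term radially to a half-disk of radius $R$. By the Dirichlet principle,
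\begin{align*}
\Lambda\|f\|^2_{\dot H^{1/2}}\le\pi\Lambda\sum_j\frac{a_j^4}4\int_0^R\chi'(r)^2\,r\,dr=(1+o(1))\,\frac\pi{64}\sum_j(2a_j)^4.
\end{align*}

At the remaining times, we use that the Fourier coefficients of $u$ and $u^2$ are $O(1/|k|)$. Splitting at $|k|=1/\e$, we see that $K*u$ and $K*u^2$ have squared $\dot H^{1/2}$ norm at most $C(\Lambda+\e\|K\|_{L^2}^2)$. As $v_\e$ is bounded, $\|f\|^2_{\dot H^{1/2}}\le C\Lambda$. These times contribute at most $CR\Lambda^2\to0$.
\end{proof}

\subsection{Proof of Theorems~\ref{t:main} and \ref{t:main2}}

Let $\e_k\to0$, and let $E_{\e_k}(v_k)$ be bounded. We apply Lemma~\ref{l:adm}(1), Proposition~\ref{p:lag} and Corollary~\ref{c:reg}. A subsequence of $(v_k)$ converges in $L^2$ to some $u\in\A$, whose potential has a Lagrangian representation with
\begin{align}\label{eq:low}
\pi\int G\le\liminf_{k\to\infty}E_{\e_k}(v_k).
\end{align}
By Proposition~\ref{p:trace}, $E_0(u)\le\pi\int G$. This proves compactness and the lower bound. The upper bound follows from Proposition~\ref{p:dense} and Lemma~\ref{l:rec} by a diagonal argument. Theorem~\ref{t:main} is proved.

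Statement (1) of Theorem~\ref{t:main2}, and the inequality $E_0(u)\lesssim[u]^4$, follow from Lemma~\ref{l:adm}(2) and Proposition~\ref{p:trace}. Applying \eqref{eq:low} and Corollary~\ref{c:reg} to a recovery sequence gives $[u]^4\lesssim E_0(u)$. Finally, $E_0$ is lower semicontinuous because it is a $\Gamma$-limit. So Proposition~\ref{p:dense} implies (3).\qed

\subsection{Proof of Corollary~\ref{c:min}}

We have $\ell L\,\he^3\log^2\he=\ell^2\he A^3$. By \eqref{eq:resc}, it is therefore enough to study the functionals $\frac{1+o(1)}6E_\e(u)-\iint u^2$ and to divide by $\ell$. By Lemma~\ref{l:adm}(3), they are bounded below by $E_\e/12-C$ for small $\e$. By Theorem~\ref{t:main}, they are thus equicoercive in $L^2$, and they $\Gamma$-converge to $\frac16E_0(u)-\iint u^2$. This gives the convergence of the infima and of almost minimizers.

By Theorem~\ref{t:main2}(3), the minimum equals the infimum over polygonal states. To see that it is negative, take the pattern of Remark~\ref{r:ex} with $T=1$ and $a=\ell/n$ for large $n$. It has $E_0\sim\ell a^3$ and $\iint u^2\sim\ell a^2$.\qed

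\end{document}
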